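\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\providecommand{\keywords}[1]{\par\medskip\noindent\textbf{\textit{Keywords---}} #1}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\theoremstyle{plain}\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\N}{\mathbb N}
\newcommand{\im}{{\rm i}}\newcommand{\dist}{\mathrm{dist}}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}

\begin{document}
\title{Lifetime and relaxation of oscillating solutions of nonlinear Schr\"odinger equations near a minimal mass ground state}
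\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study radial solutions of nonlinear Schr\"odinger equations in $\R^3$ near a ground state of minimal mass. When the mass exceeds the minimum by $\epsilon^2$, Cuccagna and Maeda showed that the frequency of the soliton can oscillate for a time $\epsilon^{-M}$, for any $M$. We prove that for analytic nonlinearities the oscillation lasts for a time $\exp(c\epsilon^{-1/2})$. For a Baire generic smooth nonlinearity we also determine what happens as $t\to\infty$. The oscillation dies out, and up to a phase and a free wave the solution converges in $\dot H^1$ to a stable ground state, whose frequency we locate up to $O(\epsilon^2)$. For such nonlinearities this proves the relaxation conjectured by Marzuola, Raynor and Simpson. No Fermi golden rule is assumed.
\keywords{Nonlinear Schr\"odinger equation; minimal mass; oscillation; radiation damping}
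\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
\im\partial_tu=-\Delta u+F(u),\qquad F(u)=g(|u|^2)u,\qquad (t,x)\in\R\times\R^3,
\end{equation}
with radial data in $H^1$. We fix $1\le p<2$ and take $g$ in the Fr\'echet space
\[
\mathcal N=\Big\{g\in C^\infty([0,\infty),\R):\ g(0)=0,\ \sup_{s\ge0}(1+s)^{n-p}|g^{(n)}(s)|<\infty\ \text{for all }n\ge0\Big\}.
\]
Suppose that, for $\omega$ near some $\omega_*>0$, there is a smooth family of positive radial $H^1$ solutions of $-\Delta\phi_\omega+\omega\phi_\omega+F(\phi_\omega)=0$. Suppose also that their mass has a nondegenerate local minimum:
\begin{equation}\label{min}
q'(\omega_*)=0<q''(\omega_*),\qquad q(\omega)=\tfrac12\|\phi_\omega\|_{L^2}^2.
\end{equation}

\begin{remark}
Such minima are observed numerically for saturated nonlinearities like $-s/(1+s)$ and $-s^3/(1+s^2)$; see \cite{BG,MRS} and the references in \cite{CM}.
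\end{remark}

Under the usual nondegeneracy condition, the ground states $e^{\im\omega t}\phi_\omega$ are orbitally stable to the right of $\omega_*$ and unstable to the left \cite{GSS}. Comech and Pelinovsky \cite{CP} proved instability at $\omega_*$ itself. Formal and numerical studies \cite{PAK,BG,MRS} found that solutions of slightly larger mass oscillate about the stable branch. Marzuola, Raynor and Simpson \cite{MRS} conjectured that these solutions eventually relax to that branch.

The oscillation was established by Cuccagna and Maeda \cite{CM}. For mass $q(\omega_*)+\epsilon^2$, they proved that the frequency moves like a particle in a potential well, with period of order $\epsilon^{-1/2}$, up to time $\epsilon^{-M}$ for every $M$. They left the behavior as $t\to\infty$ open, and explained why their normal forms do not reach it. We know of no later progress on either question. Our results can be summarized as follows.

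\begin{theorem}[informal]\label{informal}
Consider solutions of mass $q(\omega_*)+\epsilon^2$, with $0<\epsilon\ll1$, under the spectral hypotheses of \cite{CM}.
\begin{enumerate}
\item If $g$ is real analytic, the oscillations of \cite{CM} keep their amplitude up to time $\exp(c\epsilon^{-1/2})$.
\item For a generic $g\in\mathcal N$, every solution that starts in the well, with energy below the barrier, stays there for all time and satisfies, as $t\to\infty$,
\[
u(t)=e^{\im\theta(t)}\phi_{\omega_\infty}+e^{\im t\Delta}u_++o_{\dot H^1}(1),\qquad
\omega_\infty=\omega_*+\epsilon\sqrt{2/q''(\omega_*)}+O(\epsilon^2).
\]
\end{enumerate}
\end{theorem}

The precise statements are Theorems \ref{thm:exp}, \ref{thm:relax} and \ref{thm:well}. Part 2 needs less spectral information than \cite{CM}. It also shows that, for generic $g$, the oscillation does not last forever.

\begin{remark}
Three things are not proved here. First, generic is meant in the sense of Baire, so the conjecture remains open for any prescribed $g$, and in particular for analytic $g$. Second, the remainder tends to zero in $\dot H^1$ and in $L^\sigma$, $2<\sigma\le6$, but we do not exclude that some mass escapes with vanishing speed. The same difficulty appears in \cite{Tao04}. Third, we have no rate of relaxation, and so no proof that the exponent $1/2$ in part 1 is optimal.
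\end{remark}

Damping of soliton oscillations is usually derived from a Fermi golden rule, see \cite{Sigal,BP,SW,Cu}. Those works treat small oscillations about a fixed state. Here the first harmonic that can radiate has order about $\epsilon^{-1/2}$, and the oscillation fills the whole well. A related problem, the absence of small breathers for generic analytic Klein--Gordon equations in one dimension, is treated in \cite{GGSZ} by computing an exponentially small splitting. Our method computes no such quantity.

We now describe the proofs. For part 1 we construct a four dimensional manifold that is invariant up to an exponentially small error. The iteration goes back to Neishtadt and MacKay; see \cite{KW}. We combine it with the Strichartz estimates of \cite{CM}. The pairing of approximate invariance with dispersion comes from \cite{BM,CM}, where the error is polynomial.

For part 2 we classify the limits of $u(t_n+\cdot)$ as $t_n\to\infty$, in the spirit of Martel--Merle \cite{MM} and Komech--Komech \cite{KK}. These limits emit no radiation: they satisfy the two Duhamel formulas at infinite time used by Tao \cite{Tao04,Tao07}. The main new step is to deform $g$ into a \emph{nonsmooth} function. Let a high derivative of $g$ jump at $s_0$, and let the peak density $|v(t,0)|^2$ of a solution cross $s_0$ at $t=0$. Then the singular set $\{|v|^2=s_0\}$ is close to a paraboloid $t=c|x|^2$. This shape has the scaling of the Schr\"odinger equation, and we show that its vertex always radiates. By Baire's theorem, it follows that for generic smooth $g$ a nonradiating solution with a peak at the origin has constant peak density. Near the ground state, this forces it to be a standing wave.

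Section \ref{sec:setup} contains the hypotheses and the main theorems. Section \ref{sec:exp} proves Theorem \ref{thm:exp}. Section \ref{sec:nonrad} studies nonradiating solutions, and Section \ref{sec:relax} proves Theorems \ref{thm:relax} and \ref{thm:well}. Two auxiliary lemmas are proved in the appendix.

\section{Set up and main results}\label{sec:setup}

\subsection{Notation}
\begin{itemize}
\item All functions on $\R^3$ are radial, and $r=|x|$. We write $\la a,b\ra=\Re\int a\bar b\,dx$ and $\Omega(a,b)=\la\im a,b\ra$.
\item We set $Q(u)=\frac12\|u\|_{L^2}^2$ and $E(u)=\frac12\int(|\nabla u|^2+G(|u|^2))dx$, where $G(s)=\int_0^sg$. Further, $S_\omega=E+\omega Q$ and $d(\omega)=S_\omega(\phi_\omega)$, so that $d'=q$.
\item We write $\phi=\phi_{\omega_*}$ and $\mathcal T=\{e^{\im\theta}\phi:\theta\in\R\}$. Distances are taken in $H^1$.
\item On bounded subsets of $H^1$, the radial Sobolev inequality gives
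\begin{equation}\label{radial}
|u|\lesssim\min(r^{-1/2},r^{-1}),\qquad |g(|u|^2)|+|DF(u)|\lesssim W(r):=\min(r^{-p},r^{-2}).
\end{equation}
\item The embedding of radial $H^1$ in $L^\sigma$ is compact for $2<\sigma<6$. Hence $F:H^1\to L^1\cap L^{6/5}$ and $\int G(|u|^2)$ take weakly convergent sequences to convergent ones.
\item By the local theory \cite{Caz}, a solution bounded in $H^1$ is bounded in $L^2_tW^{1,6}$ on unit time intervals.
\end{itemize}

\subsection{The linearized operator}
Let $H_\omega=S_\omega''(\phi_\omega)$. For real $a,b$ we have $H_\omega(a+\im b)=L_+a+\im L_-b$, where
\[
L_-=-\Delta+\omega+g(\phi_\omega^2),\qquad L_+=L_-+2g'(\phi_\omega^2)\phi_\omega^2 .
\]
Put $\mathcal L=-\im H_{\omega_*}$, $U_2=g'(\phi^2)\phi^2$ and $U_1=g(\phi^2)+U_2$. For $\tau>0$, the function $\xi_+e^{-\im\tau t}+\bar\xi_-e^{\im\tau t}$ solves $\partial_tZ=\mathcal LZ$ if and only if
\begin{equation}\label{mode}
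(-\Delta+\omega_*\mp\tau+U_1)\xi_\pm+U_2\xi_\mp=0.
\end{equation}
A \emph{mode} is a nonzero smooth radial solution $\xi=(\xi_+,\xi_-)$ of \eqref{mode}, with $\tau>0$, that belongs to $L^2$ or, when $\tau=\omega_*$, is $O(1/r)$.

\begin{assumption}\label{ass}
We refer to the following conditions at $\omega=\omega_*$.
\begin{itemize}
\item[(H1)] Condition \eqref{min} holds. On radial functions, $L_+$ has trivial kernel and exactly one negative eigenvalue.
\item[(H2)] Every mode satisfies $\xi_+(0)+\xi_-(0)\ne0$.
\item[(H3)] $\partial_\omega\phi_\omega(0)\ne0$.
\item[(A)] Condition (H1) holds, and $\mathcal L$ has no nonzero eigenvalue and no threshold resonance.
\end{itemize}
\end{assumption}

Condition (A) is the hypothesis of \cite{CM}. The count of negative eigenvalues is implicit there, since a second one would give $\mathcal L$ a positive eigenvalue. Under (A) there are no modes, so (H2) holds. Condition (H3) will not be assumed in our theorems, thanks to the following lemma, proved in Appendix \ref{app:open}.

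\begin{lemma}\label{lem:open}
Let $g_0\in\mathcal N$ satisfy (H1) and (H2). The branch $\phi_\omega$ and its minimum $\omega_*$ continue to all $g$ in a neighborhood $\mathcal U$ of $g_0$ in $\mathcal N$, and (H1), (H2) hold there. Condition (H3) holds on an open dense subset of $\mathcal U$.
\end{lemma}

We recall some consequences of (H1). The function $\phi$ decays exponentially and $\phi'(r)<0$ for $r>0$ \cite{GNN}. Also $\phi''(0)<0$, because otherwise $\phi$ would be constant by ODE uniqueness. By \cite{CP}, see also \cite[Proposition 2.9]{CM}, the generalized kernel of $\mathcal L$ is spanned by Schwartz functions
\[
\Psi_1=\im\phi,\quad\Psi_2=\partial_\omega\phi_\omega|_{\omega=\omega_*},\quad\Psi_3,\quad\Psi_4,\qquad\mathcal L\Psi_j=\Psi_{j-1}\quad(j=2,3,4).
\]
Here $\Psi_3$ is purely imaginary and $\Psi_4$ is real. Moreover
\[
A:=\Omega(\Psi_2,\Psi_3)=\la H_{\omega_*}\Psi_3,\Psi_3\ra=\la\phi,\Psi_4\ra>0,
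\]
and the matrix $\Omega(\Psi_j,\Psi_k)$ is invertible. We denote by $P_d$ the $\Omega$-orthogonal projection onto the generalized kernel, and set $P_c=1-P_d$.

\subsection{The potential well}
From now on $\omega$ ranges in a small fixed interval about $\omega_*$. For small $\epsilon>0$ let
\[
Q_\epsilon=q(\omega_*)+\epsilon^2,\qquad V(\omega)=d(\omega)-\omega Q_\epsilon .
\]
The derivative $V'=q-Q_\epsilon$ vanishes at two points
\[
\omega_\pm=\omega_*\pm\epsilon\sqrt{2/q''(\omega_*)}+O(\epsilon^2).
\]
The depth of the well is $\mathcal E_*=V(\omega_-)-V(\omega_+)\sim\epsilon^3$. The model equation and its energy are
\begin{equation}\label{model}
\dot\omega_f=\lambda_f,\quad A\dot\lambda_f=-V'(\omega_f),\qquad
\mathcal E(\omega,\lambda)=\tfrac A2\lambda^2+V(\omega)-V(\omega_+).
\end{equation}
For fixed $c_0<1$, the orbits with $\omega_f>\omega_-$ and $0<\mathcal E\le c_0\mathcal E_*$ are periodic, with period $\sim\epsilon^{-1/2}$.

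Fix a small $\delta_0>0$. By the implicit function theorem, each $u$ with $\dist(u,\mathcal T)<\delta_0$ can be written as
\[
u=e^{\im\theta}(\phi_\omega+\eta),\qquad\la\eta,\im\phi_\omega\ra=\la\eta,\partial_\omega\phi_\omega\ra=0,
\]
with $\omega=\omega(u)$ continuous in $u$. Noting that $E(\phi_{\omega_-})=V(\omega_-)$, we define
\[
\mathcal W_\epsilon=\{u:\ \dist(u,\mathcal T)<\delta_0,\ Q(u)=Q_\epsilon,\ \omega(u)>\omega_-,\ E(u)<E(\phi_{\omega_-})\}.
\]
The next lemma is the classical energy argument of \cite{We,GSS}.

\begin{lemma}\label{lem:trap}
Assume (H1). For small $\epsilon$ we have $|\omega-\omega_*|\lesssim\epsilon$ and $\|\eta\|_{H^1}\lesssim\epsilon^{3/2}$ on $\mathcal W_\epsilon$. Solutions starting in $\mathcal W_\epsilon$ are global and remain in $\mathcal W_\epsilon$.
\end{lemma}

\begin{proof}
At $\omega_*$ we have $L_+\Psi_2=-\phi$ and $\la L_+\Psi_2,\Psi_2\ra=0$. Since $L_+$ is invertible with one negative direction, it is nonnegative on $\phi^\perp$, with null space $\R\Psi_2$. Also $L_-\ge0$, with kernel $\R\phi$. Hence
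\[
\la H_\omega\eta,\eta\ra\ge c\|\eta\|_{H^1}^2-C\la\eta,\phi_\omega\ra^2
\]
for $\omega$ near $\omega_*$. Insert $\la\eta,\phi_\omega\ra=Q_\epsilon-q(\omega)-Q(\eta)$ and expand $S_\omega(u)$. This gives
\[
E(u)\ge V(\omega)+c\|\eta\|^2_{H^1}-C(Q_\epsilon-q(\omega))^2 .
\]
For $\omega\ge\omega_-$ we have $V(\omega)-V(\omega_-)\ge c|\omega-\omega_*|^3-C\epsilon^3$, while $(Q_\epsilon-q(\omega))^2\lesssim\epsilon^4+|\omega-\omega_*|^4$. The stated bounds follow. The inequality also shows that $\omega(u)=\omega_-$ is incompatible with $E(u)<V(\omega_-)$. Conservation of $E$ and $Q$ now gives invariance.
\end{proof}

\subsection{Main theorems}

\begin{theorem}\label{thm:exp}
Assume (A), and let $g$ be real analytic on $[0,\phi(0)^2]$. Given $c_0\in(0,1)$ and $C_0>0$, there is $c>0$ such that the following holds for small $\epsilon$. Let
\begin{equation}\label{data}
\begin{gathered}
u_0=e^{\im\theta_0}(\phi_{\omega_0}+\lambda_0\Psi_3+\eta_0),\quad Q(u_0)=Q_\epsilon,\quad\omega_0>\omega_-,\\
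\mathcal E(\omega_0,\lambda_0)\le c_0\mathcal E_*,\quad\|\eta_0\|_{H^1}\le C_0\epsilon^{3/2},\quad\|P_d\eta_0\|_{H^1}\le C_0\epsilon^2.
\end{gathered}
\end{equation}
Then the solution exists for $|t|\le T:=\exp(c\epsilon^{-1/2})$. There are $C^1$ functions $\theta,\omega,\lambda$ on $[-T,T]$, with $|\omega(0)-\omega_0|+|\lambda(0)-\lambda_0|\lesssim\epsilon^2$, such that
\[
\|u(t)-e^{\im\theta(t)}\phi_{\omega(t)}\|_{H^1}\lesssim\epsilon^{3/2},\qquad
|\mathcal E(\omega(t),\lambda(t))-\mathcal E(\omega(0),\lambda(0))|\lesssim\epsilon^4 .
\]
If $(\omega_f,\lambda_f)$ solves \eqref{model} and equals $(\omega,\lambda)$ at some $t_0\in[-T,T]$, then for each $n\in\N$
\[
|\omega-\omega_f|\lesssim_n\epsilon^2,\quad|\lambda-\lambda_f|\lesssim_n\epsilon^{5/2}\qquad\text{for }|t-t_0|\le n\epsilon^{-1/2},\ |t|\le T.
\]
\end{theorem}

These are the data of \cite{CM}, written in slightly different coordinates.

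\begin{theorem}\label{thm:relax}
Let $g_0\in\mathcal N$ satisfy (H1) and (H2), and let $\mathcal U$ be as in Lemma \ref{lem:open}. There is a dense $G_\delta$ subset $\mathcal G$ of $\mathcal U$ with the following property. For each $g\in\mathcal G$ there is $\delta>0$ such that, for every solution with $\sup_{t\ge0}\dist(u(t),\mathcal T)\le\delta$, there are $\omega_\infty$, $u_+\in H^1$ and $\theta\in C^1([0,\infty))$ with
\begin{equation}\label{conv}
\lim_{t\to\infty}\|u(t)-e^{\im\theta(t)}\phi_{\omega_\infty}-e^{\im t\Delta}u_+\|_{\dot H^1}=0.
\end{equation}
In particular $e^{-\im\theta(t)}u(t)\to\phi_{\omega_\infty}$ in $L^\sigma$ for $2<\sigma\le6$.
\end{theorem}

\begin{theorem}\label{thm:well}
Let $g\in\mathcal G$ and let $\epsilon$ be small. Every solution with $u(0)\in\mathcal W_\epsilon$ satisfies \eqref{conv}, with
\[
\omega_\infty>\omega_*,\qquad0\le\omega_+-\omega_\infty\lesssim\epsilon^2.
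\]
\end{theorem}

\begin{remark}
The union of the sets $\mathcal W_\epsilon$ is open. Expanding $S_{\omega_0}$ shows that it contains the data \eqref{data} when $C_0$ is small compared with $1-c_0$. It also contains $(1+\alpha)\phi$ for all small $\alpha>0$.
\end{remark}

\section{Exponentially long oscillation}\label{sec:exp}

In this section the hypotheses of Theorem \ref{thm:exp} are in force.

\subsection{An almost invariant manifold}
Let $\Sigma^m=\{u:\la x\ra^2u\in H^m\}$. We complexify these spaces by allowing $\Re u$ and $\Im u$ to take complex values. Then $F$ is holomorphic near $\phi$ in the algebra $\Sigma^2$, and $\omega\mapsto\phi_\omega\in\Sigma^4$ is holomorphic by the implicit function theorem. The operator $\mathcal L:\Sigma^4\to\Sigma^2$ is a compact perturbation of an isomorphism, so $\mathcal L:P_c\Sigma^4\to P_c\Sigma^2$ is invertible.

Write $z=(\omega,\lambda,\mu)$. For small $\epsilon_1>0$ let
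\[
D_\varrho=\{z\in\C^3:\ |\omega-\omega_*|<\varrho\epsilon_1,\ |\lambda|<\varrho\epsilon_1^{3/2},\ |\mu|<\varrho\epsilon_1^2\}.
\]

\begin{lemma}\label{lem:manifold}
There are holomorphic maps $\Theta$, $X=(X_1,X_2,X_3)$ and $h$ on $D_3$, real for real $z$ and with $h\in P_c\Sigma^4$, such that $\Phi(z)=\phi_\omega+\lambda\Psi_3+\mu\Psi_4+h(z)$ satisfies
\begin{equation}\label{inv}
-\im\nabla E(\Phi)=\Theta\,\im\Phi+D\Phi\,X+\mathcal R .
\end{equation}
For real $z\in D_2$,
\begin{gather*}
|\Theta-\omega|+|X_1-\lambda|+|X_3|\lesssim\epsilon_1^{5/2},\qquad|X_2-\mu|\lesssim\epsilon_1^3,\\
\|D^jh\|_{\Sigma^4}\lesssim\epsilon_1^{5/2-2j}\quad(j=0,1,2),\qquad\|\mathcal R\|_{\Sigma^2}+\|D\mathcal R\|_{\Sigma^2}\le e^{-c\epsilon_1^{-1/2}}.
\end{gather*}
\end{lemma}

\begin{proof}
Put $\Theta=\omega+\nu$, $X=(\lambda+Y_1,\mu+Y_2,Y_3)$ and $Y=(\nu,Y_1,Y_2,Y_3,h)$. With $\zeta=\Phi-\phi_\omega$, we have $\mathcal R=\mathcal AY+\mathcal B(z,Y)-Dh\,X$, where
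\begin{align*}
\mathcal AY&=\mathcal Lh-\nu\Psi_1-Y_1\Psi_2-Y_2\Psi_3-Y_3\Psi_4,\\
\mathcal B&=-\im\big[(\omega-\omega_*)\zeta+F(\phi_\omega+\zeta)-F(\phi_\omega)-DF(\phi)\zeta\big]\\
&\quad-\nu\im(\Phi-\phi)-X_1(\partial_\omega\phi_\omega-\Psi_2).
\end{align*}
The map $\mathcal A:\C^4\times P_c\Sigma^4\to\Sigma^2$ is an isomorphism. For $z\in D_4$ and $\|Y\|\le\epsilon_1^2$ we have $\|\mathcal B\|\lesssim\epsilon_1^{5/2}$ and $\|D_Y\mathcal B\|\lesssim\epsilon_1$. Define
\[
Y^0=0,\qquad Y^{n+1}=-\mathcal A^{-1}\big(\mathcal B(z,Y^n)-Dh^nX^n\big).
\]
Let $\sigma=K\epsilon_1^{1/2}$, and let $d_n$ be the supremum of $\|Y^n-Y^{n-1}\|$ on $D_{4-n\sigma}$. Then $d_1\le C_*\epsilon_1^{5/2}$.

Suppose that $d_j\le2^{1-j}C_*\epsilon_1^{5/2}$ for $j\le n$, so that $\|Y^j\|\le2C_*\epsilon_1^{5/2}$ for $j\le n$. Cauchy's estimate gives
\[
\sup_{D_{\varrho-\sigma}}\|Dh\,X\|\le\sigma^{-1}\sup_{D_\varrho}\|h\|\ \sup_{D_\varrho}\big(\epsilon_1^{-1}|X_1|+\epsilon_1^{-3/2}|X_2|+\epsilon_1^{-2}|X_3|\big).
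\]
Apply it to $D(h^n-h^{n-1})X^n$ and to $Dh^{n-1}(X^n-X^{n-1})$. We obtain
\[
d_{n+1}\le C(\epsilon_1+\sigma^{-1}\epsilon_1^{1/2})d_n\le d_n/2,
\]
if $K$ is large and $\epsilon_1$ is small. Take $Y=Y^n$ with $n=\lfloor1/\sigma\rfloor-1$. Then $\mathcal R=\mathcal A(Y^n-Y^{n+1})$ is $O(2^{-n})$ on $D_3$. Cauchy's estimate on $D_2$ gives every bound except that on $Y_2$.

For real $z\in D_2$ we have $Dh\,X=O(\epsilon_1^3)$ and $\zeta=\lambda\Psi_3+O(\epsilon_1^2)$. The latter shows that $\mathcal B$ is real valued up to $O(\epsilon_1^3)$. The functional $\Omega(\Psi_2,\cdot)$ vanishes on real valued functions, and $\Omega(\Psi_2,\mathcal AY)=-AY_2$. Hence $Y_2=O(\epsilon_1^3)$.
\end{proof}

\subsection{Modulation and dispersive estimates}
We use the following result \cite[Lemma 4.6]{CM}, stated here in real notation.

\begin{lemma}\label{lem:stz}
Assume (A). If $a(t)$ is real and continuous with $\|a\|_{L^\infty}$ small, then solutions $\eta=P_c\eta$ of $\partial_t\eta=\mathcal L\eta-a(t)P_c(\im\eta)+P_cf$ satisfy, uniformly in the time interval,
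\[
\|\eta\|_{L^\infty H^1\cap L^2W^{1,6}}\lesssim\|\eta(0)\|_{H^1}+\|f\|_{L^2W^{1,6/5}} .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Let $C_1$ be a large multiple of $C_0$. Then let $L$ be large, and take $\epsilon_1=L\epsilon$. Constants named $C$ do not depend on $L$, while those in $\lesssim$ may. Put $\varrho=e^{-c\epsilon_1^{-1/2}}$ and $T=\varrho^{-1/2}$. We treat $t\ge0$, the other case being symmetric.

\emph{Coordinates.} Multiply $h$ by a cutoff, adapted to the polydiscs, that equals $1$ on $D_1$ and is supported in $D_2$. Then $\Phi$ is defined for all real $z$ near $(\omega_*,0,0)$, and $h$ obeys the same bounds. Let $\Phi_1=\im\Phi$ and $(\Phi_2,\Phi_3,\Phi_4)=(\partial_\omega,\partial_\lambda,\partial_\mu)\Phi$. We look for a decomposition
\begin{equation}\label{dec}
u=e^{\im\theta}(\Phi(z)+\eta),\qquad\Omega(\eta,\Phi_j(z))=0\quad(1\le j\le4).
\end{equation}
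We have $\Phi_j=\Psi_j+O(\epsilon_1^{1/2})$ in $\Sigma^2$. So the Jacobian of these conditions in $(\theta,z)$ differs from $-\Omega(\Psi_k,\Psi_j)$ by at most $C(\epsilon_1^{1/2}+\epsilon_1^{-3/2}\|\eta\|_{L^2})$. This is small when $\|\eta\|_{H^1}\le2C_1\epsilon^{3/2}$, by the choice of $L$.

For $u_0$, the conditions hold at $(\theta_0,\omega_0,\lambda_0,0)$ up to $O(\epsilon^2)$. Hence \eqref{dec} holds at $t=0$, with parameters changed by $O(\epsilon^2)$ and with $\|\eta(0)\|_{H^1}\le2C_0\epsilon^{3/2}$. Since $\la\eta,\Phi\ra=\la\phi,h\ra=\la\phi_\omega,\Psi_3\ra=0$,
\begin{equation}\label{mass}
Q_\epsilon=Q(\Phi)+Q(\eta)=q(\omega)+A\mu+O(\epsilon^3).
\end{equation}
In particular $z(0)\in D_{1/2}$. We work on a subinterval of $[0,T]$, starting at $0$, on which \eqref{dec} holds with $z\in D_1$ and $\|\eta\|_{H^1}\le C_1\epsilon^{3/2}$. It suffices to improve these two bounds.

\emph{Modulation equations.} Set $m=(\dot\theta-\Theta,\dot z-X)\in\R^4$ and $\mathcal L_z=-\im(E''(\Phi)+\Theta)$. By \eqref{inv},
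\[
\partial_t\eta=\mathcal L_z\eta-m_1\im\eta-\sum_km_k\Phi_k+N+\mathcal R,\qquad N=-\im\big(F(\Phi+\eta)-F(\Phi)-DF(\Phi)\eta\big).
\]
Differentiate \eqref{inv} in $z$, and use gauge invariance for $j=1$. This shows that $\mathcal L_z\Phi_j-D\Phi_j\,X$ is a linear combination of the $\Phi_k$, up to $O(\varrho)$. Moreover $\Omega(\mathcal L_za,b)=-\Omega(a,\mathcal L_zb)$. So, when we differentiate the conditions in \eqref{dec} in time, the terms linear in $\eta$ that contain no $m_k$ cancel up to $O(\varrho)$. Since $|N|\lesssim|\eta|^2+|\eta|^{2p+1}$, we obtain
\begin{equation}\label{m}
|m|\lesssim\|\eta\|_{L^6}^2+\varrho .
\end{equation}

\emph{Dispersion.} By \eqref{dec}, $\|P_d\eta\|_{\Sigma^2}\lesssim\epsilon^{1/2}\|\eta\|_{L^6}$. We also have
\begin{align*}
|N|&\lesssim|\Phi||\eta|^2+|\eta|^3+|\eta|^{2p+1},\\
|\nabla N|&\lesssim(|\Phi||\eta|+|\eta|^2+|\eta|^{2p})|\nabla\eta|+|\nabla\Phi|(|\eta|^2+|\eta|^{2p}).
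\end{align*}
H\"older's inequality gives $\|N\|_{W^{1,6/5}}\lesssim\|\eta\|_{H^1}\|\eta\|_{W^{1,6}}$. Also $\|(DF(\Phi)-DF(\phi))\eta\|_{W^{1,6/5}}\lesssim\epsilon\|\eta\|_{W^{1,6}}$. Thus $P_c\eta$ solves the equation of Lemma \ref{lem:stz}, with $a=\dot\theta-\omega_*=O(\epsilon)$ and $\|f\|_{W^{1,6/5}}\lesssim\epsilon\|\eta\|_{W^{1,6}}+\varrho$. For small $\epsilon$ it follows that
\begin{equation}\label{eta}
\|\eta\|_{L^\infty H^1\cap L^2W^{1,6}}\le CC_0\epsilon^{3/2}\le\tfrac12C_1\epsilon^{3/2}.
\end{equation}

\emph{Energy.} The vector $\nabla S_{\omega_+}(\Phi)$ has $L^2$ norm $O(\epsilon)$. It is orthogonal to $\im\nabla E(\Phi)$ and to $\im\Phi$. By \eqref{inv} and \eqref{m},
\[
\Big|\frac d{dt}S_{\omega_+}(\Phi(z))\Big|\lesssim\epsilon(\|\eta\|_{L^6}^2+\varrho).
\]
By \eqref{eta}, $S_{\omega_+}(\Phi)$ therefore varies by $O(\epsilon^4)$. On the other hand, Taylor's formula and $Q(\Phi)=Q_\epsilon+O(\epsilon^3)$ give
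\[
S_{\omega_+}(\Phi)=S_\omega(\Phi)+(\omega_+-\omega)Q(\Phi)=V(\omega)+\tfrac A2\lambda^2+\omega_+Q_\epsilon+O(\epsilon^4).
\]
So $\mathcal E(\omega,\lambda)$ varies by $O(\epsilon^4)$ and stays below $\mathcal E_*$. Consequently $\omega>\omega_-$, $|\omega-\omega_*|\le C\epsilon$ and $|\lambda|\le C\epsilon^{3/2}$. By \eqref{mass}, $|\mu|\le C\epsilon^2$. Hence $z\in D_{1/2}$, and the bootstrap closes.

Finally, Lemma \ref{lem:manifold}, \eqref{mass} and \eqref{m} give
\[
\dot\omega=\lambda+O(\epsilon^{5/2}),\qquad A\dot\lambda=-V'(\omega)+O(\epsilon^3).
\]
In the variables $(\omega-\omega_*)/\epsilon$, $\lambda/\epsilon^{3/2}$ and $\epsilon^{1/2}t$, system \eqref{model} has a bounded Lipschitz constant and these errors are $O(\epsilon)$. Gronwall's lemma gives the last assertion.
\end{proof}

\section{Nonradiating solutions}\label{sec:nonrad}

This section uses neither ground states nor smallness. We must allow nonsmooth nonlinearities. For $M\ge3$, we say that $g$ is \emph{of class $M$} if $g\in W^{M,\infty}_{\rm loc}([0,\infty))$ and $|g(s)|+s|g'(s)|\le C(s+s^p)$. A family of such $g$ is bounded if $C$ and the local norms are bounded.

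\subsection{Limit solutions}

\begin{definition}
A weakly continuous radial $v\in L^\infty(\R,H^1)$ is \emph{nonradiating} if, for all $t$,
\begin{equation}\label{duh}
v(t)=-\im\int_{-\infty}^te^{\im(t-s)\Delta}F(v(s))\,ds=\im\int_t^\infty e^{\im(t-s)\Delta}F(v(s))\,ds .
\end{equation}
\end{definition}

The integrals converge absolutely after pairing with a Schwartz function, because $F(v)\in L^\infty_tL^1_x$ and free waves decay like $|s|^{-3/2}$. An equivalent definition is that $v$ solves \eqref{nls} and $e^{-\im t\Delta}v(t)\rightharpoonup0$ as $t\to\pm\infty$.

\begin{lemma}\label{lem:limit}
\begin{enumerate}
\item Let $u$ be a solution bounded in $H^1$ on $[0,\infty)$. Then $e^{-\im t\Delta}u(t)$ has a weak limit $u_+$. Every sequence $t_n\to\infty$ has a subsequence along which $u(t_n+t)\rightharpoonup v(t)$ for all $t$, with $v$ nonradiating.
\item Let $g_n$ be bounded in class $3$ and converge locally uniformly to $g$. Let $v_n$ be nonradiating for $g_n$ and bounded in $L^\infty H^1$. Then, along a subsequence, $v_n(t)\rightharpoonup v(t)$ for all $t$, with $v$ nonradiating for $g$.
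\end{enumerate}
\end{lemma}

\begin{proof}
The same decay estimate gives the existence of $u_+$, and the formula $u(t)=e^{\im t\Delta}u_++\im\int_t^\infty e^{\im(t-s)\Delta}F(u)\,ds$. In both parts the time derivatives are bounded in $H^{-1}$, so the Arzel\`a--Ascoli theorem gives the subsequence. The nonlinear terms converge in $L^1$ for each $t$, and free waves tend weakly to zero. Dominated convergence in the Duhamel formulas yields \eqref{duh}.
\end{proof}

\subsection{Regularity}
For a nonradiating $v$, set $w=rv$ and $f=rF(v)$. Then
\begin{equation}\label{1d}
\im w_t+w_{rr}=f\quad(r>0),\qquad w(t,0)=0.
\end{equation}
A hat denotes the Fourier transform $\int e^{-\im\tau t}(\cdot)\,dt$ in time. We use the following Green function of $\partial_r^2-\tau$, where $\kappa=|\tau|^{1/2}$:
\begin{equation}\label{green}
G_\tau(r,r')=\begin{cases}-\dfrac{e^{-\kappa|r-r'|}-e^{-\kappa(r+r')}}{2\kappa},&\tau>0,\\[2mm]
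\dfrac{\sin\kappa(r'-r)}{\kappa}\,1_{\{r'>r\}},&\tau<0.\end{cases}
\end{equation}

\begin{lemma}\label{lem:reg}
Let $g$ be of class $M$ and let $v$ be nonradiating. Then
\[
v\in W^{M-1,\infty}(\R\times\R^3),\qquad\sup_r\|w(\cdot,r)\|_{C^M(\R)}<\infty .
\]
These bounds are uniform when $g$ and $\|v\|_{L^\infty H^1}$ are bounded. If $g$ is smooth near $s=0$, then for each $J$ there is $R$ such that $\partial_t^jw$ and $\partial_t^jw_r$ are bounded on $\{r\ge R\}$ for $j\le J$.
\end{lemma}

\begin{proof}
\emph{Step 1: a representation formula.} Let $\beta\in C_c^\infty(\R\setminus\{0\})$. Fix $t_0$ and $r>0$, and put
\[
\Gamma(t,r')=\frac1{2\pi}\int e^{\im\tau(t_0-t)}\beta(\tau)G_\tau(r,r')\,d\tau .
\]
Then $\Gamma(t,0)=0$ and $(-\im\partial_t+\partial_{r'}^2)\Gamma=\check\beta(t_0-t)\delta(r'-r)$. Therefore
\[
\im\frac d{dt}\int w\Gamma\,dr'=\int f\Gamma\,dr'-\check\beta(t_0-t)w(t,r).
\]
We claim that $\int w\Gamma\,dr'\to0$ as $t\to\pm\infty$. The part of $\Gamma$ with $\tau>0$ tends to zero in $L^2$. The conjugate of the other part has the form
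\[
1_{\{r'>r\}}\int e^{-\im\kappa^2t}b(\kappa)\sin\kappa(r'-r)\,d\kappa,\qquad b\in C_c^\infty(0,\infty).
\]
By nonstationary phase, as $t\to\pm\infty$ it differs by $o(1)$ in $L^2(0,\infty)$ from the free wave $\int e^{-\im\kappa^2t}b(\kappa)e^{\mp\im\kappa r}\sin(\kappa r')\,d\kappa$. Since $v$ is nonradiating, the claim follows. Hence
\[
(\check\beta*w)(t_0,r)=\iint f\Gamma\,dr'dt .
\]

Let $P_\Lambda$ be the Littlewood--Paley projections in $t$, with $\Lambda=k^2\ge1$. Take $\beta$ adapted to $|\tau|\sim\Lambda$, and use $\|\check a\|_{L^1}^2\lesssim\|a\|_{L^2}\|a'\|_{L^2}$ in the variable $\tau/\Lambda$. This gives
\[
\|\Gamma(\cdot,r')\|_{L^1_t}\lesssim\min(r',k^{-1})\big[(1+kr')^{1/2}1_{\{r'>r\}}+e^{-ck|r-r'|}\big].
\]
Fix an irrational $\gamma$ with $0<\gamma<\min(\frac14,1-\frac p2)$. Then $r^{1-2\gamma}W(r)$ is integrable, so the double integral above converges absolutely. We have shown that
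\begin{equation}\label{gain}
\|P_\Lambda w(\cdot,r)\|_\infty\lesssim\Lambda^{-\gamma}\int_0^\infty r'^{\,1-2\gamma}\big(1_{\{r'>r\}}+e^{-ck|r-r'|}\big)\|P_\Lambda f(\cdot,r')\|_\infty\,dr'.
\end{equation}

\emph{Step 2: iteration.} Let $[w]_s=\sup_r\|w(\cdot,r)\|_{C^s(\R)}$, so that $[w]_0<\infty$. Suppose that, for some $s\in\gamma\N\cup\{0\}$,
\begin{equation}\label{tame}
\|f(\cdot,r)\|_{C^s}\lesssim W(r)\|w(\cdot,r)\|_{C^s}.
\end{equation}
Then \eqref{gain} gives $[w]_{s+\gamma}\lesssim[w]_s$. For $s<1$, \eqref{tame} follows from \eqref{radial}. After finitely many steps, $w_t$ is therefore bounded, and $|w_{rr}|\lesssim1+r^{-p}|w|$ on $(0,1)$.

Integrating twice, a bound $|w|\lesssim r^\vartheta$ with $\frac12\le\vartheta<1$ improves to $|w|\lesssim r^{\min(1,\vartheta+2-p)}$, provided $\vartheta+2-p\ne1$. In the excluded case any exponent below $1$ is obtained. Starting from $\vartheta=\frac12$, we conclude that $v$ is bounded. Thus $|v|\lesssim\la r\ra^{-1}$.

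Now fix $r$ and let $\ell=\|v(\cdot,r)\|_\infty$. The function $z\mapsto\ell^{-3}F(\ell z)$ is bounded in $W^{M,\infty}$ on the unit disc and vanishes at $0$. The Moser composition estimate gives $\|f(\cdot,r)\|_{C^s}\lesssim\ell^2\|w(\cdot,r)\|_{C^s}$ for noninteger $s<M$. So \eqref{tame} holds for these $s$, and we reach $[w]_s<\infty$ for some $s>M$.

If $g$ is smooth near $0$, then \eqref{tame} holds for all noninteger $s$ when $r$ is large. For $r\ge R+1$, the part $r'\le R$ of \eqref{gain} is $O(e^{-ck})$. So we gain $\gamma$ derivatives each time we increase $R$ by one.

\emph{Step 3: space derivatives.} By \eqref{1d} and \eqref{tame}, $\partial_t^jw_{rr}$ is bounded for $j\le M-1$, and for any given $j$ when $r$ is large. The same then holds for $\partial_t^jw_r$. Hence $\partial_t^jv=\partial_t^jw/r$ is bounded for $j\le M-1$. Finally, use $\Delta v=F(v)-\im v_t$ and $\|\nabla a\|_\infty\lesssim\|a\|_\infty+\|\Delta a\|_\infty$. By induction on the number of space derivatives, all derivatives of total order at most $M-1$ are bounded.
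\end{proof}

\subsection{Radiation from a singular nonlinearity}
Write $\rho=|v|^2$. We say that $v$ is \emph{peaked at time $t$} if, for some $c>0$,
\begin{equation}\label{peak}
\rho(t,x)\le\rho(t,0)-c\min(r^2,1)\qquad\text{for all }x.
\end{equation}

\begin{proposition}\label{prop:sing}
Let $g_0\in\mathcal N$, $s_0>0$, $M\ge12$ and $\alpha\ne0$. Let $\chi\in C_c^\infty(0,\infty)$ equal $1$ near $s_0$, and put
\[
g(s)=g_0(s)+\alpha\chi(s)(s-s_0)_+^M .
\]
Then there is no nonradiating solution that is peaked at time $0$ and satisfies $\rho(0,0)=s_0$, $\rho_t(0,0)\ne0$.
\end{proposition}

\begin{proof}
Suppose that $v$ is such a solution. Replacing $v(t)$ by $\bar v(-t)$ if necessary, we assume $\rho_t(0,0)>0$. By Lemma \ref{lem:reg}, $\rho\in C^{M-2}$ and $\rho_t$ is bounded.

By \eqref{peak} and the implicit function theorem, there are $r_1,t_1>0$ and an even function $T\in C^{M-2}[-r_1,r_1]$ with the following properties. We have $T(0)=0$, $T''>0$ and $T(r_1)>t_1$. For $|t|<t_1$,
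\[
\rho(t,r)>s_0\quad\Longleftrightarrow\quad r<r_1\ \text{ and }\ t>T(r),
\]
and $\chi(\rho)=1$ on this set. Fix $R>r_1$ as in Lemma \ref{lem:reg}, with $J=M+4$.

\emph{Step 1: the structure of $\partial_t^Mf$.} By the chain rule, $\partial_t^Mf$ is a sum of terms
\[
D^lF(v)[\partial_t^{j_1}w,\partial_t^{j_2}v,\dots,\partial_t^{j_l}v],\qquad j_1\ge\dots\ge j_l\ge1,\quad\textstyle\sum j_i=M.
\]
Here $j_2\le M/2$. If $l\le M-5$, the coefficient of $\partial_t^{j_1}w$ has four bounded time derivatives. The same is true for every $l$ for the part coming from $g_0$. If $l\ge M-4$, then $j_1\le5$, and the remaining part is $r1_{\{\rho>s_0\}}$ times a polynomial in $\partial_t^jv$, $\partial_t^j\bar v$ with $j\le5$. Thus, for $|t|<t_1$,
\begin{equation}\label{struct}
\partial_t^Mf=r\,a\,1_{\{r<r_1,\ t>T(r)\}}+\sum_{j=1}^M\big(b_j\partial_t^jw+c_j\partial_t^j\bar w\big).
\end{equation}
Here $a\in C^4$, and $b_j,c_j$ have four time derivatives bounded uniformly in $r$. The sum is continuous in $t$. Computing the jump across $t=T(r)$, we find
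\[
a(0,0)=\alpha M!\,\rho_t(0,0)^Mv(0,0)\ne0.
\]

\emph{Step 2: localization.} Let $(\Pi_s)$ denote the statement that
\[
\sup_{r\le R+1}\big|(\psi\,\partial_t^jw)^\wedge(\tau,r)\big|\lesssim_\psi\la\tau\ra^{-s}\qquad\text{for all }j\le M,\ \psi\in C_c^\infty(-t_1,t_1).
\]
We know $(\Pi_0)$. Assume $(\Pi_s)$ for some $0\le s\le5/2$. Let $\zeta(r)$ be smooth, equal to $1$ on $[0,R]$ and to $0$ on $[R+1,\infty)$. Put $y=\psi\zeta\,\partial_t^Mw$. By \eqref{1d},
\[
\im y_t+y_{rr}=\psi\zeta\,\partial_t^Mf+\im\psi'\zeta\,\partial_t^Mw+\psi\,(2\zeta'\partial_t^Mw_r+\zeta''\partial_t^Mw).
\]
Multiplication by a compactly supported $W^{4,\infty}$ function of $t$ preserves Fourier decay of order $s$. The last term has decay of order $4$, by the choice of $R$. In the first term of \eqref{struct} we integrate by parts three times in $t$. For $|\tau|\ge1$ the result is
\begin{equation}\label{yhat}
\hat y_{rr}-\tau\hat y=\frac{r\,e^{-\im\tau T(r)}}{\im\tau}\,a_\tau(r)+O(|\tau|^{-s})1_{\{r\le R+1\}},
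\end{equation}
where
\[
a_\tau(r)=\big(\psi a+(\im\tau)^{-1}\partial_t(\psi a)\big)(T(r),r).
\]
The function $B_\tau=ra_\tau/T'$ is bounded in $C^2$ and supported in $[0,r_1)$. It satisfies
\begin{equation}\label{ibp}
r\,e^{-\im\tau T}a_\tau=\im\tau^{-1}B_\tau\,\partial_re^{-\im\tau T}.
\end{equation}

\emph{Step 3: $(\Pi_{5/2})$ holds.} Since $\hat y$ vanishes at $r=0$ and for large $r$, it is obtained by integrating the right side of \eqref{yhat} against $G_\tau$. As $|G_\tau|\le|\tau|^{-1/2}$, the error term contributes $O(|\tau|^{-s-1/2})$. By \eqref{ibp} and $G_\tau(r,0)=0$, the main term contributes
\[
-\tau^{-2}\int e^{-\im\tau T(r')}\,\partial_{r'}\big(G_\tau(r,r')B_\tau(r')\big)\,dr'.
\]
If $\tau>0$, then $\partial_{r'}G_\tau$ is bounded and has bounded variation, uniformly in $\tau$ and $r$. If $\tau<0$, it equals $1_{\{r'>r\}}\cos\kappa(r'-r)$, and we put the exponentials $e^{\pm\im\kappa r'}$ into the phase. In both cases $T''>0$ and van der Corput's lemma bound the integral by $C|\tau|^{-1/2}$. Hence
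\[
|\hat y|\lesssim|\tau|^{-5/2}+|\tau|^{-s-1/2}.
\]
This treats $j=M$ and $r\le R$. For $R\le r\le R+1$ we have decay of order $4$. For $j<M$, integrating by parts once in $(\Pi_s)$ gives decay of order $s+1$. So $(\Pi_s)$ implies $(\Pi_{\min(5/2,\,s+1/2)})$, and five iterations prove the claim.

\emph{Step 4: the contradiction.} Take $\psi(0)=1$, $s=5/2$ and $\tau=-\kappa^2$. The left side of \eqref{yhat} is orthogonal to $\sin\kappa r$. Using \eqref{ibp} and integrating by parts, we get
\begin{equation}\label{contra}
I(\kappa):=\int_0^{r_1}e^{\im\kappa^2T(r)}\,\partial_r\big(B_\tau\sin\kappa r\big)\,dr=O(\kappa^{-1}).
\end{equation}
We now compute $I(\kappa)$ directly. The term containing $B_\tau'$ is $O(\kappa^{-1})$ by van der Corput's lemma. In the other term put $r=x/\kappa$. For large $x$, the phases $\kappa^2T(x/\kappa)\pm x$ have increasing derivatives of size at least $cx$. So the region $x\ge X$ contributes $O(1/X)$, uniformly in $\kappa$. On $x\le X$ we use dominated convergence. With $b=T''(0)/2$, we find
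\[
\lim_{\kappa\to\infty}I(\kappa)=\frac{a(0,0)}{2b}\int_0^\infty e^{\im bx^2}\cos x\,dx=\frac{a(0,0)}{4b}\sqrt{\frac\pi b}\;e^{\im\pi/4-\im/(4b)}\ne0 .
\]
This contradicts \eqref{contra}.
\end{proof}

\subsection{Generic smooth nonlinearities}

\begin{proposition}\label{prop:baire}
There is a dense $G_\delta$ set $\mathcal G_1\subset\mathcal N$ with the following property. If $g\in\mathcal G_1$ and $v$ is a nonradiating solution that is peaked at every time, then $|v(t,0)|$ is constant.
\end{proposition}

\begin{proof}
Let $s_0>0$ be rational and let $n\in\N$. Let $\mathcal B(s_0,n)$ be the set of $g\in\mathcal N$ admitting a nonradiating solution with
\begin{equation}\label{bad}
\begin{gathered}
\|v\|_{L^\infty H^1}\le n,\qquad\rho(0,0)=s_0,\qquad|\rho_t(0,0)|\ge1/n,\\
\rho(0,x)\le s_0-n^{-1}\min(r^2,1).
\end{gathered}
\end{equation}
Suppose that $g_j\in\mathcal B(s_0,n)$ is bounded in class $4$ and converges locally uniformly to some $g$. By Lemmas \ref{lem:limit} and \ref{lem:reg}, a subsequence of the corresponding solutions converges in $C^2_{\rm loc}$. So $g$ also admits a nonradiating solution satisfying \eqref{bad}. In particular $\mathcal B(s_0,n)$ is closed.

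Suppose that $g_0$ is an interior point of $\mathcal B(s_0,n)$. Then there is $M\ge12$ such that $g_0+h\in\mathcal B(s_0,n)$ whenever $h\in C_c^\infty(s_0/2,2s_0)$ is small enough in $C^{M-1}$. Take $\chi$ supported in $(s_0/2,2s_0)$ and $\alpha\ne0$ small. Let $h$ run through mollifications of $\alpha\chi(s)(s-s_0)_+^M$. By the previous paragraph, the nonlinearity of Proposition \ref{prop:sing} admits a nonradiating solution satisfying \eqref{bad}. This is impossible, so $\mathcal B(s_0,n)$ is nowhere dense.

Let $\mathcal G_1$ be the complement of the union of these countably many sets. If $\rho(t,0)$ is not constant, it takes a positive rational value at a time where its derivative is nonzero. If $v$ is peaked at that time, a time translate of $v$ satisfies \eqref{bad} for some $n$. Hence $g\notin\mathcal G_1$.
\end{proof}

\section{Relaxation to a ground state}\label{sec:relax}

\subsection{Rigidity near the ground state}
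Let $g\in\mathcal N$. By Lemma \ref{lem:reg} and interpolation, a nonradiating solution that stays close to $\mathcal T$ in $H^1$ also stays close to it in $C^2(\R^3)$. Since $\phi'<0$ and $\phi''(0)<0$, such a solution is peaked at every time.

\begin{proposition}\label{prop:rigid}
Let $g\in\mathcal N$ satisfy (H1)--(H3), and let $I$ be an open interval containing $\omega_*$. There is $\delta>0$ with the following property. If $v$ is nonradiating, $\sup_t\dist(v(t),\mathcal T)\le\delta$ and $|v(t,0)|$ is constant, then $v=e^{\im(\omega t+\theta_0)}\phi_\omega$ for some $\omega\in I$ and $\theta_0\in\R$.
\end{proposition}

\begin{proof}
Suppose that $v_n$ are counterexamples with $\delta_n\to0$.

\emph{Step 1: the equation for the remainder.} By (H3), $|v_n(t,0)|=\phi_{\omega_n}(0)$ for some $\omega_n\to\omega_*$. Put $\phi_n=\phi_{\omega_n}$ and $\theta_n(t)=\arg\int v_n\phi_n\,dx$. Write
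\[
v_n=e^{\im\theta_n}(\phi_n+\eta_n),\qquad\beta_n=\dot\theta_n-\omega_n .
\]
Then $\la\eta_n,\im\phi_n\ra=0$, and $\eta_n\to0$ in $L^\infty_t(H^1\cap C^2)$. Moreover
\[
\im\partial_t\eta_n=(-\Delta+\dot\theta_n)\eta_n+h_n,\qquad h_n=\beta_n\phi_n+F(\phi_n+\eta_n)-F(\phi_n).
\]
Pairing with $\phi_n$ gives
\begin{equation}\label{beta}
\beta_n\la\phi_n+\eta_n,\phi_n\ra=-\la(-\Delta+\omega_n)\eta_n+F(\phi_n+\eta_n)-F(\phi_n),\phi_n\ra .
\end{equation}
Let $N_n=\sup_{t,r}\la r\ra^{-1}|r\eta_n|$. It is positive, since otherwise $\beta_n=0$ and $v_n$ is a standing wave. Put $y_n=r\eta_n/N_n$ and $k_n=rh_n/N_n$.

Since $e^{-\im t\Delta}(e^{\im\theta_n}\eta_n)\rightharpoonup0$ as $t\to-\infty$, we have
\begin{equation}\label{yn}
y_n(t,r)=-\im\int_0^\infty\!\!\int_0^\infty e^{-\im(\theta_n(t)-\theta_n(t-s))}K(s,r,r')\,k_n(t-s,r')\,dr'ds .
\end{equation}
Here $K=(4\pi\im s)^{-1/2}(e^{\im(r-r')^2/4s}-e^{\im(r+r')^2/4s})$, so that $|K|\lesssim\min(s^{-1/2},rr's^{-3/2})$. By \eqref{beta},
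\[
|k_n(t,r)|\lesssim e^{-cr}\Big(|y_n(t,r)|+\int e^{-cr'}|y_n(t,r')|\,dr'\Big)+\la r\ra|\eta_n(t,r)|^2 .
\]
By Hardy's inequality, $\sup_t\int\la r\ra^2|\eta_n|^2dr\to0$.

\emph{Step 2: compactness.} The last estimates and \eqref{yn} give
\[
1\lesssim\sup_t\int\la r\ra|k_n|\,dr\lesssim\sup_t\int e^{-cr/2}|y_n|\,dr+o(1).
\]
After translating in time, we may therefore assume that $\int e^{-cr/2}|y_n(0,r)|\,dr\gtrsim1$. In \eqref{yn}, cut out smoothly the regions $s<\sigma$, $s>1/\sigma$ and $r'>1/\sigma$. This changes $y_n$ by $\la r\ra(O(\sigma^{1/2})+o(1))$. What remains is locally Lipschitz in $(t,r)$, uniformly in $n$. So a subsequence of $y_n$ converges locally uniformly to a function $rY\not\equiv0$, with $|rY|\le\la r\ra$. Passing to the limit in \eqref{beta} and \eqref{yn}, we get
\begin{equation}\label{lin}
\begin{gathered}
Y(t)=-\im\int_0^\infty e^{-\im s(-\Delta+\omega_*)}\big(\beta\phi+DF(\phi)Y\big)(t-s)\,ds,\\
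\beta=-\|\phi\|_{L^2}^{-2}\la Y,L_+\phi\ra,\qquad\la Y,\im\phi\ra=0.
\end{gathered}
\end{equation}

We claim that, as a distribution in $t$,
\begin{equation}\label{trace}
\Re Y(\cdot,0):=\Re\,\partial_r(rY)(\cdot,0)=0 .
\end{equation}
Since $\eta_n$ is radial and bounded in $C^2$, we have $|\eta_n(t,0)|\lesssim N_n/r+r^2$ for $r\le1$. Thus $|\eta_n(t,0)|\lesssim N_n^{2/3}$. The identity $|\phi_n(0)+\eta_n(t,0)|=\phi_n(0)$ then gives $|\Re\eta_n(t,0)|\lesssim N_n^{4/3}=o(N_n)$. For $\psi\in C_c^\infty(\R)$, the equation shows that $\int\psi y_n\,dt$ has locally bounded second derivative in $r$. It therefore converges in $C^1_{\rm loc}[0,\infty)$, and \eqref{trace} follows.

\emph{Step 3: reduction to one frequency.} This is a version of Beurling's argument in spectral analysis. Consider the solutions of \eqref{lin}--\eqref{trace} with $\sup\la r\ra^{-1}|rY|<\infty$. This class is preserved by convolution in $t$ with real Schwartz functions. The compactness argument of Step 2 applies to any normalized sequence in it.

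Choose $\tau\ge0$ such that $\tau$ or $-\tau$ lies in the support of $\hat Y$. Let $\hat\psi_j$ be smooth, real and even, equal to $1$ near $\pm\tau$ and supported within $1/j$ of these points. Then $\psi_j*Y\ne0$. Normalize, translate in time and pass to the limit. We obtain a nonzero solution, still called $Y$, whose Fourier transform is supported in $\{\pm\tau\}$. As it is bounded in $t$, it has the form $Y=Y_1e^{-\im\tau t}+Y_2e^{\im\tau t}$.

\emph{Step 4: conclusion.} Suppose first that $\tau=0$. By \eqref{lin}, $Y$ decays exponentially and $H_{\omega_*}Y=-\beta\phi$. Since $\la Y,\im\phi\ra=0$, we get $Y=\beta\Psi_2$. Then \eqref{trace} and (H3) force $Y=0$, a contradiction.

Suppose now that $\tau>0$. Let $B(t)$ be the primitive of $\beta$ with mean zero. Then
\[
Z=Y+\im B\phi=\xi_+e^{-\im\tau t}+\bar\xi_-e^{\im\tau t}
\]
solves $\partial_tZ=\mathcal LZ$, and it is nonzero because $\la Y,\im\phi\ra=0$. So $\xi$ solves \eqref{mode}, and \eqref{trace} gives $\xi_+(0)+\xi_-(0)=0$.

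By \eqref{lin}, $Y_1$ and $Y_2$ are the images of exponentially decaying functions under $(-\Delta+\omega_*-\tau-\im0)^{-1}$ and $(-\Delta+\omega_*+\tau)^{-1}$. Hence $\xi_-$ decays exponentially, and so does $\xi_+$ if $\tau<\omega_*$. If $\tau\ge\omega_*$, then
\[
r\xi_+=c_+e^{\im kr}+O(e^{-cr}),\qquad k=\sqrt{\tau-\omega_*},
\]
and this expansion can be differentiated. With $y_\pm=r\xi_\pm$, the quantity
\begin{equation}\label{flux}
\Im(\bar y_+y_+'+\bar y_-y_-')
\end{equation}
is independent of $r$ by \eqref{mode}. It vanishes at $r=0$ and tends to $k|c_+|^2$ at infinity. So $c_+=0$ unless $\tau=\omega_*$. In every case $\xi$ is a mode, and this contradicts (H2).
\end{proof}

\subsection{Proofs of Theorems \ref{thm:relax} and \ref{thm:well}}
For the cubic equation, the following lemma is a consequence of Tao's theorem \cite{Tao04}. In Appendix \ref{app:comp} we prove it for $g\in\mathcal N$, using his splitting into incoming and outgoing waves.

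\begin{lemma}\label{lem:comp}
Let $u$ be a solution bounded in $H^1$ on $[0,\infty)$, and let $u_+$ be as in Lemma \ref{lem:limit}. If $t_n\to\infty$ and $u(t_n)\rightharpoonup v_0$, then $u(t_n)-e^{\im t_n\Delta}u_+\to v_0$ in $\dot H^1$. Moreover
\begin{equation}\label{energy}
E(u)=E(v_0)+\tfrac12\|\nabla u_+\|_{L^2}^2 .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:relax}]
Let $\mathcal G$ consist of the $g\in\mathcal U\cap\mathcal G_1$ that satisfy (H3). It is a dense $G_\delta$ subset of $\mathcal U$, by Lemma \ref{lem:open} and Proposition \ref{prop:baire}. Fix $g\in\mathcal G$, and choose $I$ so that $q'$ vanishes in $I$ only at $\omega_*$. Let $\delta$ be small.

Every limit solution $v$ from Lemma \ref{lem:limit} stays within $\delta$ of $\mathcal T$, by weak lower semicontinuity. It is thus peaked at all times. By Propositions \ref{prop:baire} and \ref{prop:rigid}, every weak limit point of $u(t)$ has the form $e^{\im\theta_0}\phi_\omega$ with $\omega\in I$.

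By \eqref{energy}, $E(\phi_\omega)$ is the same for all these limit points. Since $\frac d{d\omega}E(\phi_\omega)=-\omega q'(\omega)$, at most two values of $\omega$ can occur. The set of weak limit points of a bounded continuous curve is weakly connected. So only one value $\omega_\infty$ occurs.

Put $\theta(t)=\arg\int u(t)\phi_{\omega_\infty}dx$. Then $e^{-\im\theta(t)}u(t)\rightharpoonup\phi_{\omega_\infty}$, and Lemma \ref{lem:comp} gives \eqref{conv}. The last assertion follows by interpolation, since free $H^1$ waves tend to zero in $L^\sigma$ for $2<\sigma\le6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:well}]
By Lemma \ref{lem:trap}, Theorem \ref{thm:relax} applies when $\epsilon$ is small. Weak convergence gives $q(\omega_\infty)\le Q_\epsilon$, that is, $\omega_-\le\omega_\infty\le\omega_+$. By \eqref{energy},
\[
E(\phi_{\omega_\infty})\le E(u)<E(\phi_{\omega_-}).
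\]
Since $E(\phi_\omega)$ increases on $[\omega_-,\omega_*]$, we must have $\omega_\infty>\omega_*$. Furthermore,
\[
\omega_\infty\big(Q_\epsilon-q(\omega_\infty)\big)=E(\phi_{\omega_\infty})-V(\omega_\infty)<V(\omega_-)-V(\omega_+)\lesssim\epsilon^3 .
\]
Finally, $Q_\epsilon-q(\omega_\infty)=\int_{\omega_\infty}^{\omega_+}q'\gtrsim\epsilon(\omega_+-\omega_\infty)$. Hence $\omega_+-\omega_\infty\lesssim\epsilon^2$.
\end{proof}

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{lem:open}}\label{app:open}
The implicit function theorem continues $\phi_\omega$ and $\omega_*$ smoothly in $g$. The continued solution is positive, because $0$ remains the lowest eigenvalue of $L_-$. Condition (H1) persists, and the exponential decay of $\phi$ is locally uniform in $g$.

\emph{Condition (H2) is open.} Suppose that $g_n\to g_0$, and that $g_n$ has a mode $\xi_n$ of frequency $\tau_n>0$ violating (H2). For $g_0$, and for each $g_n$ at its own $\omega_*$, the generalized kernel is four dimensional. The Riesz projection for a small disc about $0$ has constant rank. So $\tau_n$ stays away from $0$.

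Normalize $y_n=r\xi_n$ in $L^\infty$. Dropping the index $n$, we have
\[
y_\pm(r)=-\int_0^\infty\mathcal K_{\omega_*\mp\tau}(r,r')\,(U_1y_\pm+U_2y_\mp)(r')\,dr'.
\]
Here $\mathcal K_\sigma$ is the Dirichlet Green function of $-\partial_r^2+\sigma$, taken outgoing for $\sigma<0$. It is continuous in $\sigma\in\R$, and $|\mathcal K_\sigma|\le\min(r',|\sigma|^{-1/2})$. This bound shows that $\tau_n$ is bounded and that $\int r'e^{-cr'}|y_n|\,dr'\gtrsim1$.

A subsequence of $y_n$ therefore converges in $C^1_{\rm loc}$ to a nonzero solution of the same integral equation for $g_0$. This solution has $\tau>0$ and $y_+'(0)+y_-'(0)=0$. By the argument using \eqref{flux}, it gives a mode. This contradicts (H2) for $g_0$.

\emph{Condition (H3) is open and dense.} Let $\Xi(g)=\partial_\omega\phi_\omega(0)|_{\omega=\omega_*}$. This is continuous in $g$. Suppose that $\Xi(g)=0$. It suffices to find $h\in C_c^\infty(0,\infty)$ with $\dot\Xi\ne0$, where the dot is the derivative along $g+\alpha h$ at $\alpha=0$.

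Let $\mathcal Z_\omega=L_+^{-1}\delta_0$. The function $r\mathcal Z_\omega$ is smooth in $(\omega,r)$ and equals $1/4\pi$ at $r=0$. From $\dot\phi_\omega=-L_+^{-1}(h(\phi_\omega^2)\phi_\omega)$ we get
\[
\dot\phi_\omega(0)=-\int h(\phi_\omega^2)\phi_\omega\mathcal Z_\omega\,dx,\qquad\dot q(\omega)=\int h(\phi_\omega^2)\phi_\omega\,\partial_\omega\phi_\omega\,dx,\qquad\dot\omega_*=-\frac{\partial_\omega\dot q}{q''} .
\]
Let $c_*$ be the value of $\partial_\omega^2\phi_\omega(0)/q''$ at $\omega_*$, and put $Z_\omega=\mathcal Z_\omega+c_*\partial_\omega\phi_\omega$. Then, at $\omega=\omega_*$,
\[
\dot\Xi=-\partial_\omega\int h(\phi_\omega^2)\phi_\omega Z_\omega\,dx
=4\pi\int_0^\infty h(\phi^2)\Big[\partial_r\Big(\frac{r^2\phi\Psi_2Z}{\phi'}\Big)-r^2\partial_\omega(\phi_\omega Z_\omega)\Big]dr .
\]
In the second equality we used $2\phi h'(\phi^2)=\partial_r[h(\phi^2)]/\phi'$ and integrated by parts.

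Since $\Psi_2(0)=0$ and $L_+\Psi_2=-\phi$, we have $\Psi_2=\phi(0)r^2/6+O(r^4)$. Also $\partial_\omega(\phi_\omega Z_\omega)$ is bounded near $r=0$. The bracket thus equals
\[
\frac{\phi(0)^2}{12\pi\phi''(0)}\,r+O(r^2).
\]
Any nonzero $h\ge0$ supported slightly below $\phi(0)^2$ gives $\dot\Xi\ne0$. \qed

\subsection{Proof of Lemma \ref{lem:comp}}\label{app:comp}
Let $b(t)=u(t)-e^{\im t\Delta}u_+$, so that $b(t_n)\rightharpoonup v_0$. Fix $\kappa>0$. Let $a_n$ be the projection of $b(t_n)-v_0$ onto frequencies of size at least $2\kappa$. Then $a_n\rightharpoonup0$ in $H^1$, and the complementary part is $O(\kappa)$ in $\dot H^1$. So it suffices to prove that $\la\nabla b(t_n),\nabla a_n\ra\to0$.

Let $\psi_n$ be the odd extension of $ra_n$ to $\R$. Take a smooth function $m$ with $m=0$ on $(-\infty,\kappa]$ and $m=1$ on $[2\kappa,\infty)$. Define
\[
\tilde\psi_n^\pm=m(\mp\im\partial_x)(1_{\{x>0\}}\psi_n),\qquad a_n^\pm(r)=\frac{\tilde\psi_n^\pm(r)-\tilde\psi_n^\pm(-r)}r .
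\]
Then $a_n=a_n^++a_n^-$, and $a_n^\pm\rightharpoonup0$ in $H^1$. Put $A_n^\pm(s)=e^{\pm\im s\Delta}a_n^\pm$ for $s\ge0$.

The kernel of $e^{\pm\im s\partial_x^2}m(\mp\im\partial_x)$ has phase $k(x-x')\mp sk^2$, with $\pm k\ge\kappa$. For $|x|\le\kappa s$ and $x'>0$, the derivative of this phase in $k$ has modulus at least $s|k|+x'$. Repeated integration by parts shows that the kernel and its $x$-derivatives are $O((s+x')^{-N})$ there, for every $N$ and $s\ge1$. Hence
\begin{equation}\label{out}
|\nabla A_n^\pm(s,x)|\lesssim_\kappa s^{-10}\qquad\text{for }s\ge1,\ |x|\le\kappa s.
\end{equation}

We use the Duhamel formula towards the future for $a_n^+$, and towards the past for $a_n^-$:
\begin{align*}
\la\nabla b(t_n),\nabla a_n^+\ra&=\int_0^\infty\la\im\nabla F(u(t_n+s)),\nabla A_n^+(s)\ra\,ds,\\
\la\nabla b(t_n),\nabla a_n^-\ra&=\la\nabla(u(0)-u_+),\nabla A_n^-(t_n)\ra-\int_0^{t_n}\la\im\nabla F(u(t_n-s)),\nabla A_n^-(s)\ra\,ds .
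\end{align*}
The first term in the second line tends to zero by \eqref{out}.

By \eqref{radial}, $|\nabla F(u)|\lesssim W|\nabla u|$. So $\nabla F(u)$ is bounded in $L^1_{t,x}$ on unit time intervals, and its $L^2$ norm on $|x|\ge\kappa s$ is $O_\kappa(s^{-2})$. Together with \eqref{out}, this shows that the part $s\ge S$ of both integrals is $O_\kappa(1/S)$.

For $s\le S$ we split space into three regions. On $|x|<\sigma$, the $L^{3/2}$ norm of $W$ tends to zero with $\sigma$, while $\nabla u$ and $\nabla A_n^\pm$ are bounded in $L^2_tL^6_x$. On $|x|>1/\sigma$ we have $W\le\sigma^2$. In the remaining region $W$ is bounded, and $\nabla A_n^\pm\to0$ in $L^2_{t,x}$ by weak convergence and local smoothing. Letting $n\to\infty$, then $\sigma\to0$, then $S\to\infty$, we obtain the convergence in $\dot H^1$.

It follows that $\|\nabla u(t_n)\|_{L^2}^2\to\|\nabla v_0\|_{L^2}^2+\|\nabla u_+\|_{L^2}^2$. The potential energy is weakly continuous, and \eqref{energy} follows. \qed

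\end{document}
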